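\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\bP{{\mathbf P}}
\def\bE{{\mathbf E}}
\def\Sd{{\mathbb S}^{d-1}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\fB{{\mathfrak B}}
\def\fc{{\mathfrak c}}
\def\eps{\varepsilon}
\def\1{{\mathbf 1}}

\title[Martin boundary in a random environment]{The Green function and the Martin boundary of random walks in a random environment on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an almost sure Ney--Spitzer theorem for random walks in an i.i.d.\ environment on $\Z^d$, $d\geq 4$, free or killed outside an open cone. For the free walk at weak disorder, it gives the exact asymptotics of the Green function in every direction, and the full Martin boundary is a sphere of minimal points. For ballistic walks satisfying Sznitman's condition (T), it holds at any disorder in an open set of directions around the velocity. In dimensions $2$ and $3$, an arbitrarily weak random killing destroys these asymptotics. The proof combines a renewal decomposition, a finite-size criterion and concentration inequalities.
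\end{abstract}

\maketitle

\section{Introduction}

The positive harmonic functions of a transient Markov chain are determined by the behavior of its Green function $G(x,y)$ for distant $y$. The limits of the kernel $G(x,y)/G(x_0,y)$ form the \emph{Martin boundary}. Every non-negative harmonic function is a unique mixture of the minimal ones among these limits, and the associated Doob transform converges to a minimal boundary point. We refer to Dynkin~\cite{Dynkin} and to Chapter~IV of Woess~\cite{Woess} for this theory.

For homogeneous random walks on $\Z^d$ the basic result is the theorem of Ney and Spitzer~\cite{NS}. If the walk has a drift and satisfies a Cram\'er condition, then $G(x,y)$ is equivalent to a multiple of $\|y\|^{-(d-1)/2}e^{\alpha(u)\cdot(x-y)}$, where $u=y/\|y\|$. The Martin boundary is therefore the sphere of directions.

Extensions to non-homogeneous chains on $\Z^d$ have mostly concerned walks which are modified along a boundary. Doney~\cite{Doney} treated the half-line. Kurkova and Malyshev~\cite{KM} and Ignatiouk-Robert and Loree~\cite{IL} treated reflected and killed walks in the quadrant, and Duraj, Raschel, Tarrago and Wachtel~\cite{DRTW} centered walks in convex cones. Ignatiouk-Robert~\cite{IR} obtained the Ney--Spitzer asymptotics in the interior directions of an arbitrary open cone, and suggested looking for them in less homogeneous situations. All these works use the translation invariance of the walk away from the boundary.

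When the transition probabilities are chosen independently at each site, there is no region of homogeneity. The exponential decay rate of the Green function was studied by Zerner~\cite{Ze1,Ze2}. For $d\geq4$, quenched and averaged rates agree at weak disorder, by Flury~\cite{Flury}, Zygouras~\cite{Zy1} and Bazaes et al.~\cite{BMRS}, and near the velocity of a ballistic walk, by Yilmaz~\cite{Y1}. Yilmaz~\cite{Y2} also constructed positive eigenfunctions of exponential type, one parameter at a time. For random potentials, generalized Busemann functions were constructed by Groathouse, Janjigian and Rassoul-Agha~\cite{GJR}.

The results closest to ours go beyond the exponential scale. Berger, Cohen and Rosenthal~\cite{BCR} proved a local limit theorem in total variation, with a random prefactor, for ballistic walks in $d\geq4$. Ioffe and Velenik~\cite{IV} proved the almost sure convergence of normalized point-to-hyperplane partition functions in a weak random potential. They left as an open problem an almost sure point-to-point formula with random amplitudes. For directed polymers, such factorizations have been studied by Sinai~\cite{Sinai}, Hurth et al.~\cite{HKNN} and Junk~\cite{Junk}. These results do not determine the Martin boundary, for which one needs the limit of the kernel in a fixed environment along \emph{all} sequences.

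In this paper we prove such a statement for $d\geq4$. Every small i.i.d.\ perturbation of a Ney--Spitzer walk has the sphere as its Martin boundary, and its Green function has the Ney--Spitzer form with two stationary random amplitudes. This carries the theorems of \cite{NS} and \cite{IR} over to random environments, and solves the problem of Ioffe and Velenik for bounded potentials. Near the velocity of a walk satisfying condition (T), no smallness assumption is needed. We also show that the asymptotics fail for $d=2,3$.

Several of our tools are known. The decomposition of paths at regeneration levels is that of \cite{SZ} and \cite{IV}. The lower tail estimate follows Carmona and Hu~\cite{CH} and Caravenna, Toninelli and Torri~\cite{CTT}. Non-intersection of two walks is used as in Berger and Zeitouni~\cite{BZ}. The main new step is a quadratic convolution inequality for the $L^q$ norms of the weights of bridges. It yields a finite-size criterion in the spirit of Simon~\cite{Simon}, which allows us to move the direction, the law of the environment and the exponent $q$. Directions on the boundary of a cone, and directions far from the velocity at strong disorder, are not treated here.

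\section{Main results}\label{sec-main}

Let $\omega_x=(p(x,x+v))_{v\in\Z^d}$, $x\in\Z^d$, be i.i.d.\ random sub-probability vectors. Their joint law is denoted by $\bP$, the expectation by $\bE$ and the norm of $L^q(\bP)$ by $\|\cdot\|_q$. In a given environment, $(Z(n))$ is the Markov chain with transition probabilities $p(x,y)$, the missing mass being a killing probability. Its law is $\P_x$, and $G(x,y)=\sum_n\P_x(Z(n)=y)$. The following ellipticity condition is always assumed.

\medskip\noindent
{\em (A1): There are $\eps\geq0$ and a sub-probability measure $\mu$, whose support generates $\Z^d$ as a semigroup, such that
\[
e^{-\eps}\mu(v)\leq p(x,x+v)\leq e^{\eps}\mu(v),\qquad x,v\in\Z^d .
\]}
We add to it one of the next two conditions.

\medskip\noindent
{\em (A2): The function $P(\alpha)=\sum_v\mu(v)e^{\alpha\cdot v}$ is finite in a neighborhood of the set $D=\{\alpha\in\R^d:P(\alpha)\leq1\}$, and $\inf P<1$.}

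\medskip\noindent
{\em (A3): The measure $\mu$ is the step distribution of the simple random walk, there is no killing, and Sznitman's condition (T) holds.}

\medskip
For a probability measure $\mu$, (A2) is the hypothesis of Ney and Spitzer. It also covers centered walks with a positive killing rate. Condition (T) is the standard ballisticity condition of \cite{Sz}, and is recalled in Section~\ref{sec-ballistic}.

Let $\cC\subset\R^d$ be a non-empty open cone with vertex $0$, possibly $\R^d$ itself. We put $\cE=\cC\cap\Z^d$, we let $\tau$ be the first time when the walk visits $\Z^d\setminus\cC$, and
\[
G_\cC(x,y)=\sum_{n\geq0}\P_x(Z(n)=y,\ \tau>n),\qquad x,y\in\cE .
\]
The cone is called \emph{admissible} if the walk killed at $\tau$ is irreducible on $\cE$. This depends only on $\mu$. Throughout the paper $u_y=y/\|y\|$ and $\nu=(d-1)/2$. A random field is called \emph{stationary} if its value at $x$ is its value at $0$ in the environment shifted by $x$.

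\begin{defi}\label{def-NS}
The walk has the \emph{Ney--Spitzer property} on an open set $U\subset\Sd$ if there are non-random continuous functions $\alpha:U\to\R^d$ and $\fc:U\to(0,\infty)$, and stationary fields $\varphi_u(x)$, $\psi_u(x)$, $u\in U$, of mean one, such that the following holds on a single event of probability one.
\begin{itemize}
\item[(i)] $\varphi_u(x)$ and $\psi_u(x)$ are strictly positive and continuous in $u$, and the function $h_u(x)=e^{\alpha(u)\cdot x}\varphi_u(x)$ is harmonic.
\item[(ii)] For every admissible cone $\cC$ and every $u\in U\cap\cC$, the function
\[
h^\cC_u(x)=h_u(x)-\E_x\bigl(h_u(Z(\tau)),\ \tau<\infty\bigr),\qquad x\in\cE,
\]
is a strictly positive minimal harmonic function of the walk killed at $\tau$. It is continuous in $u$, and its Doob transform tends to infinity in the direction $u$.
\item[(iii)] For such $\cC$ and $u$ and every $x\in\cE$, as $\|y\|\to\infty$ and $u_y\to u$,
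\begin{equation}\label{eq-main}
G_\cC(x,y)\sim \fc(u_y)\,h^\cC_{u_y}(x)\,\psi_{u_y}(y)\,\|y\|^{-(d-1)/2}\,e^{-\alpha(u_y)\cdot y}.
\end{equation}
\end{itemize}
\end{defi}

Our first result concerns weak disorder and all directions.

\begin{theorem}\label{th-weak}
Let $d\geq4$ and let $\mu$ satisfy (A2). There is $\eps_0>0$, depending only on $\mu$, such that in every i.i.d.\ environment satisfying (A1) with $\eps\leq\eps_0$, the walk has the Ney--Spitzer property on the whole sphere $\Sd$.
\end{theorem}

By \eqref{eq-main}, the Martin kernel $G_\cC(x,y)/G_\cC(x_0,y)$ tends to $h_u^\cC(x)/h_u^\cC(x_0)$. By (ii), this defines a continuous injection of $U\cap\cC$ into the minimal Martin boundary. Taking $\cC=\R^d$ and using the compactness of the sphere, we obtain the full compactification.

\begin{cor}
Under the hypotheses of Theorem~\ref{th-weak}, the following holds for almost every environment. A sequence $y_n\to\infty$ converges in the Martin compactification if and only if $y_n/\|y_n\|$ converges. The Martin boundary is homeomorphic to $\Sd$, and all its points are minimal. Every non-negative harmonic function equals $\int h_u\,\rho(du)$ for a unique finite measure $\rho$ on $\Sd$.
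\end{cor}

In the second result, the strength of the disorder is arbitrary.

\begin{theorem}\label{th-ballistic}
Let $d\geq4$ and assume (A1), with any $\eps$, and (A3). Then the walk has the Ney--Spitzer property on a neighborhood of the direction $u^0$ of its velocity. Moreover $h_{u^0}=1$, so that almost surely all bounded harmonic functions are constant.
\end{theorem}

For the simple random walk in a random potential with $d=2,3$, quenched and averaged decay rates are known to differ, see Zygouras~\cite{Zy2}. This leaves open the possibility that \eqref{eq-main} holds with the quenched rate. The last result excludes every rate.

\begin{theorem}\label{th-low}
Let $d\in\{2,3\}$ and assume (A1) and (A2), with $p(x,x+v)=\xi_x\mu(v)$ for non-constant i.i.d.\ variables $\xi_x\in[e^{-\eps},1]$. For any non-empty open $U\subset\Sd$ and any continuous $a:U\to\R$, the family
\[
X(y)=\log G(0,y)+\nu\log\|y\|+\|y\|\,a(u_y),\qquad u_y\in U,
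\]
is not tight. In particular, the Ney--Spitzer property fails on $U$.
\end{theorem}

The plan of the proofs of Theorems~\ref{th-weak} and~\ref{th-ballistic} is as follows. Up to exponentially localized end pieces, $G(x,y)e^{\alpha\cdot(y-x)}$ is the total weight $B(x,y)$ of the bridges from $x$ to $y$. We study the condition
\begin{equation}\label{eq-bubble}
\sum_{y\in\Z^d}\|B(0,y)\|_q^2<\infty .
\end{equation}
The influence of a site $z$ on $B(0,y)$ is controlled by two independent bridges, from $0$ to $z$ and from $z$ to $y$ (Lemma~\ref{lem-influence}). This implies that \eqref{eq-bubble} is an open condition, and that it forces polynomial decay (Lemma~\ref{lem-open}). Then $B(x,y)$ depends essentially on the environment near $x$ and near $y$ only. For $q=400d$ the errors can be summed over all end points and all directions, which gives the Ney--Spitzer property locally (Proposition~\ref{prop-criterion}). At weak disorder, \eqref{eq-bubble} is inherited from the homogeneous walk. For ballistic walks we prove it for $q=2$, and then increase $q$ geometrically.

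\section{Proof of Theorem~\ref{th-weak}}

Until the end of the proof of Lemma~\ref{lem-local}, we assume only (A1) and $d\geq4$. These results will also be used for Theorem~\ref{th-ballistic}.

We fix a signed coordinate direction. After a symmetry of the lattice it is $e_1$, and we call $x_1$ the \emph{level} of $x$. For a path $\gamma=(\gamma_0,\ldots,\gamma_n)$ and $\alpha\in\R^d$, let $|\gamma|=n$, $r(\gamma)=\max_i\|\gamma_i-\gamma_0\|$, $\ell_z(\gamma)=\#\{i<n:\gamma_i=z\}$ and
\[
w_\alpha(\gamma)=e^{\alpha\cdot(\gamma_n-\gamma_0)}\prod_{i<n}p(\gamma_i,\gamma_{i+1}).
\]
A time $k$ is a \emph{cut} of a finite or infinite path if the level is strictly lower than that of $\gamma_k$ at all earlier times, and at least that of $\gamma_k$ at all later times. A finite path is a \emph{bridge} if $0$ and $n$ are cuts. It is a \emph{piece} if it has no cut $k$ with $0<k<n$.

Let $B(x,y)$ be the sum of $w_\alpha$ over the bridges from $x$ to $y$. Let $S(x,y)$, $\Lambda(x,y)$, $R(x,y)$ and $I(x,y)$ be the sums over the pieces from $x$ to $y$ whose set of cuts is, respectively, $\emptyset$, $\{n\}$, $\{0\}$, and $\{0,n\}$ with $n\geq1$. The trivial path is counted in $B$, $\Lambda$ and $R$. Splitting a path at all its cuts gives the matrix identities
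\begin{equation}\label{eq-renewal}
B=\sum_{j\geq0}I^j,\qquad g=S+\Lambda BR,\qquad\text{where } g(x,y)=G(x,y)e^{\alpha\cdot(y-x)}.
\end{equation}
The variable $\Lambda(x,a)$ depends only on the levels below $a_1$, the variables $I(a,b)$ and $B(a,b)$ on the levels in $[a_1,b_1)$, and $R(b,y)$ on the levels from $b_1$ on. Hence \emph{in each term of these matrix products the factors are independent}. We put
\[
f(v)=\bE I(0,v),\qquad F(\alpha)=\sum_vf(v),\qquad t(y)=\bE B(0,y)=\sum_{j\geq0}f^{*j}(y).
\]

\begin{defi}
Let $q\geq2$, $\kappa>0$ and $K<\infty$. A point $\alpha^0\in\R^d$ is \emph{$(q,\kappa,K)$-regular} if $\eps\leq K$, $\|\alpha^0\|\leq K$ and $\|\Xi_0\|_q\leq K$, where
\[
\Xi_x=\sum_{\text{pieces $\gamma$ starting at $x$}}(1+|\gamma|)\,w_{\alpha^0}(\gamma)\,e^{4\kappa r(\gamma)} .
\]
\end{defi}

Let $\alpha^0$ be such a point, and let $\alpha$ belong to the ball $\fB=\{\|\alpha-\alpha^0\|\leq\kappa\}$. Until Proposition~\ref{prop-criterion}, the constants $C,c>0$ depend only on $\mu,q,\kappa,K$. Each of $S,\Lambda,R,I$ is bounded at $(x,y)$ by $\Xi_xe^{-3\kappa\|y-x\|}$. By independence,
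\begin{equation}\label{eq-rough}
\Bigl\|\sup_{\alpha\in\fB}I^j(x,y)\Bigr\|_q\leq C^je^{-2\kappa\|y-x\|}.
\end{equation}
We let
\[
m(y)=\|B(0,y)\|_q,\qquad \chi(v)=e^{-\kappa\|v\|}\1_{\{v_1\geq0\}},\qquad M=m*\chi .
\]
These functions vanish at negative levels, and $m\leq M$. A bridge from $0$ to $y$ has at most $y_1$ pieces, so that
\begin{equation}\label{eq-rough2}
m(y)\leq C^{y_1}e^{-2\kappa\|y\|},\qquad M(y)\leq C^{1+y_1}e^{-\kappa\|y\|}.
\end{equation}

\begin{lemma}\label{lem-renewal}{\bf The averaged renewal function.}
In the interior of $\fB$, the function $F$ is analytic, $\partial_1F>0$, and the Hessian of $F$ is positive definite. If $F(\alpha)\leq1$, then $\sum_{y_1=n}t(y)\leq1$ for all $n$. If $F(\alpha)=1$, then $t(y)\leq C(1+y_1)^{-\nu}$ and, uniformly in such $\alpha$,
\[
t(y)\sim c_\alpha\,y_1^{-\nu}\quad\text{as }y_1\to\infty\text{ with }\operatorname{dist}(y,\R\nabla F(\alpha))=o(\sqrt{y_1}),
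\]
where $c_\alpha>0$ is continuous in $\alpha$.
\end{lemma}

\begin{proof}
The argument is classical, and we give it because we need the uniformity. Fix $s$ in the support of $\mu$ with $s_1>0$. For each $v\in\{0,e_1,\ldots,e_d\}$ choose a path of positive weight with displacement $v$. Adding $N$ steps $s$ at each end, with $N$ large, turns it into a bridge with displacement $2Ns+v$. The displacements of the pieces of these $d+1$ bridges form a finite set which generates the group $\Z^d$, and on which $f\geq c$. Moreover $f(v)\leq Ke^{-3\kappa\|v\|}$, and $f$ is carried by $\{v_1\geq1\}$. The first two assertions follow.

The probability measures $f$ satisfying these bounds form a compact family. Write $v=(v_1,v')$ and $\hat f(\zeta,\theta)=\sum_vf(v)\zeta^{v_1}e^{i\theta\cdot v'}$. Then $\hat t_n(\theta)=\sum_{y_1=n}t(y)e^{i\theta\cdot y'}$ is the coefficient of $\zeta^n$ in $1/(1-\hat f)$. Since the support of $f$ generates $\Z^d$, the only zero of $1-\hat f$ with $|\zeta|\leq1$ and $\theta\in[-\pi,\pi]^{d-1}$ is $(1,0)$. There $\partial_\zeta\hat f=\lambda:=\sum_v v_1f(v)\geq1$. The implicit function theorem gives a simple zero $\zeta(\theta)$ for small $\theta$, with
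\[
-\log\zeta(\theta)=i\theta\cdot\rho-\tfrac12\theta\cdot\Sigma\theta+O(\|\theta\|^3).
\]
Here $\rho=\lambda^{-1}\sum_vv'f(v)$, and $\lambda\Sigma$ is the covariance matrix of $v'-\rho v_1$ under $f$, which is positive definite. By the residue theorem, for a small $\delta>0$,
\[
\hat t_n(\theta)=\frac{\zeta(\theta)^{-n-1}}{\partial_\zeta\hat f(\zeta(\theta),\theta)}\1_{\{\|\theta\|\leq\delta\}}+O(e^{-cn}).
\]
By compactness, all these estimates are uniform in $f$. Fourier inversion gives, uniformly in $f$ and $y'$,
\[
\lambda(2\pi n)^{\nu}\sqrt{\det\Sigma}\;t(n,y')=\exp\Bigl(-\frac{(y'-n\rho)\cdot\Sigma^{-1}(y'-n\rho)}{2n}\Bigr)+o(1).
\]
Since $\nabla F(\alpha)=\lambda(1,\rho)$, the lemma is proved.
\end{proof}

Let $B^z(x,y)$ be the sum of $\ell_z(\gamma)w_\alpha(\gamma)$ over the bridges from $x$ to $y$. For an integer $L\geq1$ and $y_1-x_1\geq2L$, let $\cF_L=\cF_L(x,y)$ be the $\sigma$-field generated by the $\omega_z$ with $z_1<x_1+L$ or $z_1\geq y_1-L$.

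\begin{lemma}\label{lem-influence}{\bf Influence of the middle levels.}
We have $\|B^z(0,y)\|_q\leq CM(z)M(y-z)$ and
\[
\bigl\|B(0,y)-\bE(B(0,y)\,|\,\cF_L)\bigr\|_q^2\leq C\sum_{L\leq z_1<y_1-L}M(z)^2M(y-z)^2 .
\]
\end{lemma}

\begin{proof}
All the steps of a bridge which start at $z$ belong to one piece. Hence, with $I^z$ defined like $B^z$,
\[
B^z(0,y)=\sum_{a_1\leq z_1<b_1}B(0,a)\,I^z(a,b)\,B(b,y),
\]
and the three factors are independent. A piece from $a$ to $b$ through $z$ satisfies $\|z-a\|+\|b-z\|\leq3r(\gamma)$. Thus $\|I^z(a,b)\|_q\leq K\chi(z-a)\chi(b-z)$, which proves the first bound.

Starting from $\cF_L$, reveal the remaining $\omega_z$ one at a time. Let $\Delta_z$ be the martingale differences of $B(0,y)$. The bridges with $\ell_z=0$ do not contribute to $\Delta_z$, and the others have total weight at most $B^z(0,y)$. Therefore $\|\Delta_z\|_q\leq2\|B^z(0,y)\|_q$. The inequalities of Burkholder and Minkowski give $\|\sum_z\Delta_z\|_q^2\leq C\sum_z\|\Delta_z\|_q^2$.
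\end{proof}

We now compute the conditional expectation. Consider the bridges from $x$ to $a$ for which the final time is the only cut of level at least $x_1+L$. Let $\Phi_L(x,a)$ be the conditional expectation of their total weight, given the levels below $x_1+L$. In the same way, consider the bridges from $b$ to $y$ for which the initial time is the only cut of level at most $y_1-L$. Let $\Psi_L(b,y)$ be the conditional expectation of their total weight, given the levels from $y_1-L$ on. Split a bridge at its first and last cuts with level in $[x_1+L,y_1-L]$. By independence,
\begin{equation}\label{eq-cond}
\bE(B(x,y)\,|\,\cF_L)=\sum_{a,b}\Phi_L(x,a)\,t(b-a)\,\Psi_L(b,y)+\Theta_L(x,y),
\end{equation}
where $\Theta_L$ comes from the bridges having no such cut. The bridges defining $\Phi_L$, $\Psi_L$ and $\Theta_L$ have at most $2L$ pieces. By \eqref{eq-rough},
\begin{equation}\label{eq-ends}
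\Bigl\|\sup_{\alpha\in\fB}\,(\Phi_L+\Psi_L+\Theta_L)(x,y)\Bigr\|_q\leq C^Le^{-2\kappa\|y-x\|}.
\end{equation}

\begin{lemma}\label{lem-open}{\bf Condition \eqref{eq-bubble} is open and improves itself.}
Consider a sequence of environments, with the same $\mu$, for which $\alpha^0$ is $(q,\kappa,K)$-regular, and points $\alpha_j\in\fB$ with $F_j(\alpha_j)=1$. Suppose that the corresponding functions $m_j$ converge pointwise to a function $m_\infty\in\ell^2(\Z^d)$. Then there is $C'<\infty$ such that, for all large $j$,
\begin{equation}\label{eq-decay}
\sum_y(1+y_1)^{1/4}M_j(y)^2+\sup_y\,(1+y_1)^{2\nu}M_j(y)^2\leq C' .
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $j$. Put $V=M^2$, $V_L=V\1_{\{y_1\geq L\}}$ and $H=\chi*\chi*\chi*t^2$. In \eqref{eq-cond}, the variables $\Phi_L(x,a)$ and $\Psi_L(b,y)$ are independent. So \eqref{eq-ends} gives $\|\bE(B(0,y)|\cF_L)\|_q\leq C^L(\chi*t*\chi)(y)$ when $y_1\geq2L$. When $y_1<2L$, the same bound holds for $m(y)$ by \eqref{eq-rough2}. Since $(\chi*k)^2\leq C\chi*k^2$ for any function $k\geq0$, Lemma~\ref{lem-influence} yields
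\begin{equation}\label{eq-key}
V\leq C^LH+C\,\chi*V_L*V_L\qquad\text{for all }L\geq1 .
\end{equation}

For an integer $N$ and a function $k\geq0$ vanishing at negative levels, let
\[
[k]_0=\sum_{0\leq y_1\leq N}k(y),\qquad [k]_1=\sum_{0\leq y_1\leq N}(1+y_1)^{1/4}k(y)+\sup_{0\leq y_1\leq N}(1+y_1)^{2\nu}k(y).
\]
In a convolution one of the two levels is at least half of their sum. Hence $[k*k']_1\leq C([k]_1[k']_0+[k]_0[k']_1)$. Since $d\geq4$, we have $\nu-1/4>1$, and Lemma~\ref{lem-renewal} gives $[t^2]_1\leq C$. Therefore $[H]_1\leq C$, uniformly in $N$. Write $T(N)=[V_L]_0$. From \eqref{eq-key} we obtain a constant $C_1$, independent of $j,L,L',N$, such that
\begin{align}
[V]_1&\leq C_1^L+C_1T(N)\,[V]_1,\label{eq-absorb}\\
T(N)&\leq T(L')+C_1^L(L')^{-1/4}+C_1T(N-1)^2,\qquad N>L'\geq L.\label{eq-induction}
\end{align}
To get \eqref{eq-induction}, sum \eqref{eq-key} over the levels in $(L',N]$, and note that each factor $V_L$ is then evaluated at a level at most $N-L$.

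Let $\delta=1/(9C_1)$. Since $M_\infty=m_\infty*\chi$ is in $\ell^2$, we can fix $L$ such that $\sum_{y_1\geq L}M_\infty(y)^2<\delta$. We then fix $L'\geq L$ with $C_1^L(L')^{-1/4}\leq\delta$. The quantity $T(L')$ involves finitely many levels. By \eqref{eq-rough2} and dominated convergence, $T(L')\leq\delta$ for all large $j$. For these $j$, induction on $N$ in \eqref{eq-induction} gives
\[
T(N)\leq2\delta+9C_1\delta^2=3\delta\qquad\text{for all }N.
\]
As $[V]_1$ is finite by \eqref{eq-rough2}, inequality \eqref{eq-absorb} gives $[V]_1\leq\frac32C_1^L$. Let $N\to\infty$.
\end{proof}

\begin{prop}\label{prop-criterion}{\bf A local criterion.}
Let $q=400d$. Suppose that $\alpha^0$ is $(q,\kappa,K)$-regular, that $F(\alpha^0)=1$, and that \eqref{eq-bubble} holds at $\alpha^0$. Then the walk has the Ney--Spitzer property on a neighborhood $U$ of $u^0=\nabla F(\alpha^0)/\|\nabla F(\alpha^0)\|$, with $\alpha(u^0)=\alpha^0$.
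\end{prop}

The next three lemmas are stated under the hypotheses of this proposition. Apply Lemma~\ref{lem-open} to sequences $\alpha_j\to\alpha^0$ in the given environment. It shows that \eqref{eq-decay} holds, with one constant, on a compact neighborhood $\cK$ of $\alpha^0$ in the hypersurface $\{F=1\}$. We take $\cK$ in the interior of $\fB$. By Lemma~\ref{lem-renewal} the hypersurface has positive curvature. If $\cK$ is small, $\nabla F/\|\nabla F\|$ is therefore a homeomorphism from $\cK$ onto a neighborhood of $u^0$. Let $U$ be the interior of this neighborhood, and let $u\mapsto\alpha(u)$ be the inverse map. Note that $\inf_{u\in U}u_1>0$.

From now on $\alpha\in\cK$, and constants may also depend on the law of the environment and on $\cK$. In the sums of Lemma~\ref{lem-influence}, one of the points $z$, $y-z$ has level at least $y_1/2$. We use the supremum in \eqref{eq-decay} for this point and the sum for the other one. For $n=y_1-x_1\geq2L$ we obtain
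\begin{equation}\label{eq-moments}
\begin{gathered}
\|B(x,y)\|_q^2+\sum_z\|B^z(x,y)\|_q^2\leq Cn^{-2\nu},\\
\bigl\|B(x,y)-\bE(B(x,y)\,|\,\cF_L)\bigr\|_q\leq Cn^{-\nu}L^{-1/8}.
\end{gathered}
\end{equation}
Put $\Phi_L(x)=\sum_a\Phi_L(x,a)$ and $\Psi_L(y)=\sum_b\Psi_L(b,y)$. Both have mean one, because $f$ is a probability measure.

\begin{lemma}\label{lem-amplitudes}{\bf Moments of the amplitudes.}
Uniformly in $\alpha\in\cK$ and $L\geq1$,
\[
\|\Phi_L(x)\|_q+\|1/\Phi_L(x)\|_q\leq C,\qquad\|\Phi_{2L}(x)-\Phi_L(x)\|_q\leq CL^{-1/8}.
\]
The same bounds hold for $\Psi_L$.
\end{lemma}

\begin{proof}
Let $y\to\infty$ at bounded distance from the ray $\R_+\nabla F(\alpha)$, and put $W=B(0,y)/t(y)$. Let $\mathcal G_L$ be generated by the levels below $L$. The ratio $t(y-a)/t(y)$ tends to $1$ and is at most $C(1+\|a\|)^\nu$. By \eqref{eq-ends},
\[
\bE(W\,|\,\mathcal G_L)=\sum_a\Phi_L(0,a)\frac{t(y-a)}{t(y)}\longrightarrow\Phi_L(0)\quad\text{in }L^q .
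\]
For $y_1\geq3L$ we have $\bE(W|\mathcal G_{2L})-\bE(W|\mathcal G_L)=\bE\bigl(W-\bE(W|\cF_L)\,\big|\,\mathcal G_{2L}\bigr)$. So \eqref{eq-moments} gives the bounds on $\Phi_L$ and on $\Phi_{2L}-\Phi_L$. By Jensen's inequality and Fatou's lemma, it remains to show that $\|1/W\|_q\leq C$ for large $y$.

Let $W'\leq W$ be the contribution of the bridges staying in a finite box, so large that $\bE W'\geq3/4$. Let $\beta_z$ be the mean of $\ell_z$ when such a bridge is chosen with probability proportional to its weight. Then $\beta_z\leq B^z(0,y)/(t(y)W')$. By \eqref{eq-moments} and the inequalities of Paley--Zygmund and Markov, the event
\[
\mathcal A=\Bigl\{W'\geq\tfrac12,\ \sum_z\beta_z^2\leq C\Bigr\}
\]
has probability at least $c$, if $C$ is large. For $\omega\in\mathcal A$ and any environment $\tilde\omega$, condition (A1) and Jensen's inequality give
\[
\log W'(\tilde\omega)\geq-\log2-2\eps\sum_z\beta_z(\omega)\1_{\{\omega_z\neq\tilde\omega_z\}} .
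\]
Talagrand's inequality \cite[Section~4.1]{Tal} states that, in a finite product of probability spaces, $\bP(\mathcal A')\,\bP(d_T(\cdot,\mathcal A')\geq s)\leq e^{-s^2/4}$, where
\[
d_T(\omega,\mathcal A')=\sup_{\sum b_z^2\leq1}\ \inf_{\tilde\omega\in\mathcal A'}\ \sum_zb_z\1_{\{\omega_z\neq\tilde\omega_z\}} .
\]
For $\mathcal A'=\{W'\leq e^{-s}/2\}$ we have $d_T(\cdot,\mathcal A')\geq cs$ on $\mathcal A$. Hence $\bP(W\leq e^{-s}/2)\leq Ce^{-cs^2}$, as required. For $\Psi_L$, use $B(-y,0)/t(y)$ and condition on the levels from $-L$ on.
\end{proof}

We write $C_\omega$ for almost surely finite constants which depend on the environment.

\begin{lemma}\label{lem-factor}{\bf Almost sure factorization.}
There are a continuous function $\fc>0$ and stationary fields $\varphi_u,\psi_u$ of mean one such that, almost surely, the following holds. The fields are continuous in $u\in U$, and $\varphi_u(x)^{\pm1}$ and $\psi_u(x)^{\pm1}$ are positive and at most $C_\omega(1+\|x\|)^2$. As $\|y\|\to\infty$, uniformly in $u_y\in U$ and $\|x\|\leq\|y\|^{1/3}$,
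\[
G(x,y)\sim h_{u_y}(x)N(y),\qquad\text{where }N(y)=\fc(u_y)\psi_{u_y}(y)\|y\|^{-\nu}e^{-\alpha(u_y)\cdot y}.
\]
\end{lemma}

\begin{proof}
In this proof $L$ runs over the powers of $2$. By \eqref{eq-ends} and the Borel--Cantelli lemma, almost surely, for large $L$ and all $\|x\|\leq L^6$,
\begin{equation}\label{eq-tail}
\sum_{\|a-x\|>L^2}\ \sup_{\alpha\in\cK}\ \bigl(\Phi_L(x,a)+\Psi_L(a,x)\bigr)\leq e^{-L}.
\end{equation}
For fixed $x$ and $\alpha$, Lemma~\ref{lem-amplitudes} shows that the bounds
\begin{equation}\label{eq-net}
\Phi_L(x)^{\pm1}\leq L^{1/40},\qquad|\Phi_{2L}(x)-\Phi_L(x)|\leq L^{-1/10}
\end{equation}
fail with probability at most $CL^{-q/40}=CL^{-10d}$. There are $O(L^{9d})$ pairs $(x,\alpha)$ with $\|x\|\leq L^6$ and $\alpha$ in an $L^{-3}$-net of $\cK$. Almost surely, \eqref{eq-net} holds for all of them when $L$ is large.

Changing $\alpha$ into $\alpha'$ multiplies $\Phi_L(x,a)$ by $e^{(\alpha'-\alpha)\cdot(a-x)}$. If $\|\alpha'-\alpha\|\leq L^{-3}$, then by \eqref{eq-tail}, $\Phi_L(x)$ and $\Phi_{2L}(x)$ are multiplied by $1+O(1/L)$, up to an error $O(e^{-L})$. So \eqref{eq-net} holds on all of $\cK$ with doubled right-hand sides. It follows that $\Phi_L(x)$ converges uniformly on $\cK$ to a continuous function $\Phi(x)$ of $\alpha$. Moreover $\Phi(x)\sim\Phi_L(x)$ uniformly in $\alpha$ and $\|x\|\leq L^6$, and $\Phi(x)^{\pm1}\leq C_\omega(1+\|x\|)$. The convergence also holds in $L^q$, so that $\bE\Phi(x)=1$. The same statements hold for $\Psi=\lim\Psi_L$.

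Now let $u_y\in U$, $\alpha=\alpha(u_y)$ and $L^5\leq\|y\|<32L^5$. Let $\|a\|\leq L^2$ and $\|b-y\|\leq L^2$. For a given $L$ there are $O(L^{9d})$ such triples $(y,a,b)$. By \eqref{eq-cond}, \eqref{eq-ends}, \eqref{eq-moments} and the same union bound, almost surely, for large $L$, all of them satisfy
\[
\Bigl|B(a,b)-\sum_{a',b'}\Phi_L(a,a')\,t(b'-a')\,\Psi_L(b',b)\Bigr|\leq y_1^{-\nu}L^{-1/10}.
\]
The terms with $\|a'-a\|>L^2$ or $\|b'-b\|>L^2$ contribute $O(Le^{-L})$, by \eqref{eq-tail} and since $t\leq1$. In the other terms, $b'-a'$ is within $4L^2=o(\sqrt{y_1})$ of $y$, so that $t(b'-a')\sim c_\alpha y_1^{-\nu}$. Since $\Phi_L(a)\Psi_L(b)\geq L^{-1/20}/4$, we get uniformly
\begin{equation}\label{eq-bridge}
B(a,b)\sim c_\alpha y_1^{-\nu}\Phi(a)\Psi(b).
\end{equation}

It remains to add the end pieces. Put
\[
\tilde\varphi(x)=\sum_a\Lambda(x,a)\Phi(a)\geq\Phi(x),\qquad\tilde\psi(y)=\sum_b\Psi(b)R(b,y)\geq\Psi(y).
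\]
By the Borel--Cantelli lemma, $\Xi_x\leq C_\omega(1+\|x\|)$. So both series converge uniformly on $\cK$, and $\tilde\varphi(x)+\tilde\psi(x)\leq C_\omega(1+\|x\|)^2$. By independence, their means are $\sum_a\bE\Lambda(0,a)$ and $\sum_b\bE R(0,b)$, which are continuous in $\alpha$.

Let $\|x\|\leq\|y\|^{1/3}$, so that $\|x\|\leq L^2/2$ for large $L$. In the identity $g=S+\Lambda BR$, the term $S(x,y)$ and the terms $\Lambda(x,a)B(a,b)R(b,y)$ with $\|a\|>L^2$ or $\|b-y\|>L^2$ have total mean at most $Ce^{-\kappa L^2}$. Almost surely, for large $L$, their sum is at most $e^{-L}$ for all such $x,y$. The corresponding tails of $\tilde\varphi(x)$ and $\tilde\psi(y)$ are also $O(e^{-L})$. Hence \eqref{eq-bridge} gives $g(x,y)\sim c_\alpha y_1^{-\nu}\tilde\varphi(x)\tilde\psi(y)$. We conclude by setting, for $\alpha=\alpha(u)$,
\[
\varphi_u=\tilde\varphi/\bE\tilde\varphi(0),\qquad\psi_u=\tilde\psi/\bE\tilde\psi(0),\qquad\fc(u)=c_\alpha u_1^{-\nu}\,\bE\tilde\varphi(0)\,\bE\tilde\psi(0).\qedhere
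\]
\end{proof}

\begin{lemma}\label{lem-bounds}{\bf Upper bounds.}
Almost surely, for all $x$ and all large $y$ with $u_y\in U$,
\begin{equation}\label{eq-dom}
G(x,y)\leq C_\omega(1+\|x\|)^Ce^{\alpha(u_y)\cdot x}N(y).
\end{equation}
Almost surely, for every $u\in U$ and every open cone $\cC'\ni u$, there are $C_\omega$ and $c>0$, depending on $u$ and $\cC'$, such that
\begin{equation}\label{eq-off}
G(x,z)h_u(z)\leq C_\omega(1+\|x\|)^Ce^{-c\|z-x\|}h_u(x)\qquad\text{whenever }z-x\notin\cC'.
\end{equation}
\end{lemma}

\begin{proof}
If $\alpha\in\fB$ and $F(\alpha)\leq1$, then $t\leq1$, and $\bE g(x,y)\leq C$ by \eqref{eq-renewal}. Summing with polynomial weights, we get almost surely
\begin{equation}\label{eq-poly}
G(x,y)e^{\alpha\cdot(y-x)}\leq C_\omega(1+\|x\|)^{d+1}(1+\|y\|)^{d+1}.
\end{equation}
This holds with $\alpha=\alpha(u_y)$ for all $x$ and all $y$ with $u_y\in U$. It also holds for all $x,y$ and each rational $\alpha\in\fB$ with $F(\alpha)<1$, the constant then depending on $\alpha$. The first version gives \eqref{eq-dom} when $\|x\|>\|y\|^{1/3}$. Otherwise \eqref{eq-dom} follows from Lemma~\ref{lem-factor}.

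Let $v\neq u$ be a unit vector. Then $(v-u)\cdot u<0<(v-u)\cdot v$. Moving $\alpha(u)$ slightly in the direction $v-u$, we find a rational $\alpha'\in\fB$ with $F(\alpha')<1$ and $(\alpha'-\alpha(u))\cdot v>0$. By compactness, there are $c>0$ and finitely many such points $\alpha'$ with the following property: for each $v\in\Sd\setminus\cC'$, one of them satisfies $(\alpha'-\alpha(u))\cdot v\geq2c$. Now \eqref{eq-off} follows from \eqref{eq-poly} at these points and from the bounds on $\varphi_u^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-criterion}]
Fix an environment in which Lemmas~\ref{lem-factor} and~\ref{lem-bounds} hold. Let $\|y\|\to\infty$ with $u_y\to u\in U$. Then $G(x,y)/N(y)\to h_u(x)$ for every $x$. A single step is a piece, so $p(x,z)e^{\alpha\cdot(z-x)}\leq\Xi_xe^{-3\kappa\|z-x\|}$. By \eqref{eq-dom} we can pass to the limit in the identity $G(x,y)=\sum_zp(x,z)G(z,y)$, $y\neq x$. Hence $h_u$ is harmonic, and (i) is proved.

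Let $\cC\ni u$ be admissible. Choose an open convex cone $\cC'\ni u$ whose closure is contained in $\cC\cup\{0\}$. By the strong Markov property,
\[
G_\cC(x,y)=G(x,y)-\sum_{z\notin\cC}\P_x(Z(\tau)=z,\ \tau<\infty)\,G(z,y).
\]
The probability in the sum is at most $G(x,z)$, and $z-x\notin\cC'$ for all but finitely many $z\notin\cC$. By \eqref{eq-dom}, \eqref{eq-off} and dominated convergence,
\begin{equation}\label{eq-conelimit}
G_\cC(x,y)/N(y)\to h_u^\cC(x).
\end{equation}
In particular $h^\cC_u\geq0$. The same domination gives the continuity in $u$, and the Markov property shows that $h_u^\cC$ is harmonic for the killed walk.

If $x\in\cC'$ and $z\notin\cC$, then $z-x\notin\cC'$ and $\|z-x\|\geq c\|x\|$. So \eqref{eq-off} gives $h^\cC_u(x)/h_u(x)\to1$ as $x\to\infty$ in $\cC'$. By irreducibility, $h_u^\cC>0$ on $\cE$, and (iii) follows from \eqref{eq-conelimit}.

Started at $x$, the Doob transform by $h_u^\cC$ visits $z$ on average at most $G(x,z)h_u(z)/h^\cC_u(x)$ times. It is therefore transient. By \eqref{eq-off}, it spends a finite time outside $x+\cC'$, however narrow $\cC'$ is. Thus it tends to infinity in the direction $u$. By (iii), the Martin kernel converges to $h_u^\cC/h_u^\cC(x_0)$ along almost all of its trajectories. The limit of a Doob transform is almost surely a minimal boundary point \cite{Dynkin}, so $h_u^\cC$ is minimal.
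\end{proof}

\begin{lemma}\label{lem-local}{\bf The Ney--Spitzer property is local.}
If it holds on finitely many open sets, then it holds on their union.
\end{lemma}

\begin{proof}
We show that two systems $(\alpha,\fc,\varphi,\psi)$ and $(\alpha',\fc',\varphi',\psi')$ agree almost surely at each common direction $u$. By continuity they then agree on the whole overlap. By (iii), $h_u/h_u(0)=h'_u/h'_u(0)$. By stationarity, the variables $\log(\varphi_u(x)/\varphi'_u(x))$ form a tight family, so $\alpha(u)=\alpha'(u)$. Then $\varphi_u/\varphi'_u$ is invariant under shifts. By ergodicity and the normalization, it equals $1$.

Next, (iii) shows that $\fc(u_y)\psi_{u_y}(y)/(\fc'(u_y)\psi'_{u_y}(y))\to1$ as $y\to\infty$ with $u_y\to u$. This ratio converges in law to $\fc(u)\psi_u(0)/(\fc'(u)\psi'_u(0))$, which thus equals $1$. Taking means gives $\fc(u)=\fc'(u)$ and $\psi_u=\psi'_u$.
\end{proof}

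We now assume (A2). Let $w^\circ_\alpha$ denote the weights of the homogeneous walk, for which $p(x,x+v)=\mu(v)$.

\begin{lemma}\label{lem-homog}{\bf Pieces of the homogeneous walk.}
If $P(\alpha^0)=1$ and $\partial_1P(\alpha^0)>0$, then for some $\kappa>0$,
\[
\sum_{\text{pieces $\gamma$ starting at $0$}}(1+|\gamma|)\,w^\circ_{\alpha^0}(\gamma)\,e^{\kappa|\gamma|+4\kappa r(\gamma)}<\infty .
\]
Hence there is $K$ such that $\alpha^0$ is $(q,\kappa,K)$-regular for every environment with $\eps\leq\kappa$.
\end{lemma}

\begin{proof}
The weights $w^\circ_{\alpha^0}$ define a random walk, with law $\P^\circ$, whose step $\zeta$ has an exponential moment and whose level $Y(n)$ has a positive drift. Let $T$ be the first strict record time of $Y$ after its first negative value, with $T=\infty$ if $Y$ stays non-negative. Then $\P^\circ(T<\infty)<1$. If $n<T<\infty$, then either $Y(j)<0$ for some $j\geq n/2$, or $Y(n)\leq Y(i)$ for some $i\leq n/2$. Both events have exponentially small probability. So $\E^\circ(e^{\lambda T},\,T<\infty)<1$ for small $\lambda>0$.

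Start at the first strict record time, which also has an exponential tail, and iterate $T$ until it is infinite. This produces a cut $\sigma>0$ with an exponential moment. The first $n$ steps form a piece only if $\sigma\geq n$. By the Cauchy--Schwarz inequality, the terms with $|\gamma|=n$ add up to at most
\[
(1+n)e^{\kappa n}\,\P^\circ(\sigma\geq n)^{1/2}\bigl(\E^\circ e^{8\kappa\|\zeta\|}\bigr)^{n/2}.
\]
This is summable for small $\kappa$. The last assertion follows from $w_\alpha(\gamma)\leq e^{\eps|\gamma|}w^\circ_\alpha(\gamma)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th-weak}]
Let $q=400d$. The set $\{P=1\}$ is compact, and $\nabla P$ does not vanish on it. At each of its points $\alpha^0$, Lemma~\ref{lem-homog} applies in a suitable coordinate direction, with some $\kappa$. Cover $\{P=1\}$ by finitely many of the open balls $\fB'=\{\|\alpha-\alpha^0\|<\kappa/2\}$. We take $\eps$ smaller than each of the corresponding $\kappa$.

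The set $\mathcal D=\{\alpha:\sum_y\bE G(0,y)e^{\alpha\cdot y}<\infty\}$ is convex, and (A1) gives
\[
\{P<e^{-\eps}\}\subset\mathcal D\subset\{P<e^{\eps}\}.
\]
The compact sets $\{e^{-\eps}\leq P\leq e^\eps\}$ decrease to $\{P=1\}$ as $\eps\to0$. So for small $\eps$, the set $\mathcal D$ is bounded and non-empty, and the balls $\fB'$ cover its boundary. Inside each of these balls $\mathcal D=\{F<1\}$, by \eqref{eq-renewal}.

We claim that for small $\eps$, condition \eqref{eq-bubble} holds at all points of $\fB'\cap\{F=1\}$, for each of the balls. Otherwise it fails along a sequence of environments with $\eps_j\to0$, at points $\alpha_j\to\alpha_\infty$ of a single ball with $F_j(\alpha_j)=1$. The weight of each path tends to $w^\circ_{\alpha_\infty}$, uniformly in the environment. By Lemma~\ref{lem-homog} and dominated convergence, the functions $F^\circ$ and $t^\circ$ of the homogeneous walk at $\alpha_\infty$ satisfy $F^\circ(\alpha_\infty)=1$ and $m_j(y)\to t^\circ(y)$. By Lemma~\ref{lem-renewal},
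\[
\sum_yt^\circ(y)^2\leq C\sum_{n\geq0}(1+n)^{-\nu}<\infty .
\]
Lemma~\ref{lem-open} then gives \eqref{eq-bubble} for large $j$, a contradiction. This determines $\eps_0$.

Let $\eps\leq\eps_0$ and $u\in\Sd$. A point $\alpha$ maximizing $\alpha\cdot u$ on the closure of $\mathcal D$ belongs to one of the balls $\fB'$. There $F(\alpha)=1$, and $\nabla F(\alpha)$ is a positive multiple of $u$. This point is $(q,\kappa/2,K+\kappa)$-regular and satisfies \eqref{eq-bubble}. By Proposition~\ref{prop-criterion}, the Ney--Spitzer property holds near $u$. Compactness of the sphere and Lemma~\ref{lem-local} complete the proof.
\end{proof}

\section{Proof of Theorem~\ref{th-ballistic}}\label{sec-ballistic}

Assume (A1) and (A3), and let $\overline\P_x=\bE\,\P_x$ be the averaged law. For a unit vector $\ell$, let $\sigma$ be the first positive cut of the trajectory, with the level of $x$ defined as $x\cdot\ell$. Condition (T) means that, for some $\ell$, we have $Z(n)\cdot\ell\to\infty$ almost surely and $\max_{n\leq\sigma}\|Z(n)\|$ has an exponential moment under $\overline\P_0$.

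We use the following results of Sznitman~\cite{Sz}, which are summarized in \cite[Section~2.5]{Y2}. Under (T), the walk has a non-random velocity $\mathrm v\neq0$. For every $\ell$ with $\ell\cdot\mathrm v>0$, condition (T) holds in the direction $\ell$, and $\sigma$ has moments of all orders. Moreover $\beta:=\overline\P_0(0\text{ is a cut})>0$. We can therefore take $\ell=e_1$. In this section $\alpha=\alpha^0=0$.

The first $n$ steps form a piece only if $n\leq\sigma$. Hence
\[
\Xi_0\leq\E_0\Bigl((1+\sigma)^2\exp\bigl(4\kappa\max_{n\leq\sigma}\|Z(n)\|\bigr)\Bigr).
\]
By the inequalities of Jensen and Cauchy--Schwarz, for every $q\geq2$ the point $0$ is $(q,\kappa,K)$-regular for some $\kappa$ and $K$. Splitting the trajectory at $\sigma$ gives $\beta=F(0)\beta$, so $F(0)=1$. It remains to check \eqref{eq-bubble}. We write $m_q(y)=\|B(0,y)\|_q$.

\begin{lemma}\label{lem-two}{\bf The second moment.}
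We have $\sum_ym_2(y)^2<\infty$.
\end{lemma}

\begin{proof}
Run two conditionally independent walks from $0$ in the same environment, and average over the environment. Call $z$ a \emph{common cut point} if each trajectory has a cut at which it is located at $z$. Let $\pi$ be the probability that $0$ is a common cut point and that there is no other. The variable $B(0,z)$ depends on the levels below $z_1$, whereas the continuations after a cut at $z$ use only the other levels. So the probability that $0$ is a common cut point and $z$ is the last one equals $m_2(z)^2\pi$. Therefore
\[
\pi\sum_zm_2(z)^2=\operatorname{Prob}(0\text{ is a common cut point, and there are finitely many}).
\]
It suffices to show that the right-hand side is positive, since this forces $\pi>0$.

Start two walks at $a=e_1$ and $a'=e_1+Ne_2$. Let $\mathcal A$ be the event that both stay at levels at least $1$ and that their ranges are disjoint. The weights of disjoint paths are independent. So $\mathcal A$ has the same probability whether the walks use one environment or two independent ones. This probability is thus at least
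\[
\beta^2-\sum_z\bE G(a,z)\,\bE G(a',z).
\]
By Lemma~\ref{lem-renewal}, $t\in\ell^2$, and then $\bE G(0,\cdot)\in\ell^2$ by \eqref{eq-renewal}. The last sum therefore tends to $0$ as $N\to\infty$, and $\mathcal A$ has positive probability for some $N$. By ellipticity, two walks from $0$ reach $a$ and $a'$ along fixed bridges with probability bounded below. If $\mathcal A$ then occurs, $0$ is a common cut point and there are finitely many.
\end{proof}

\begin{lemma}\label{lem-all}{\bf All moments.}
For every $q\geq2$, we have $\sum_ym_q(y)^2<\infty$.
\end{lemma}

\begin{proof}
Suppose that this holds for some $q\geq2$. Lemma~\ref{lem-open}, applied to a constant sequence, gives $\sum_y(1+y_1)^{1/4}m_q(y)^2<\infty$. By \eqref{eq-rough2}, $m_q(y)\leq e^{-\kappa\|y\|}$ when $\|y\|\geq Cy_1$. Hence
\[
\sum_y(1+\|y\|)^{1/4}m_q(y)^2<\infty .
\]
A bridge to $y$ ends at its first visit to the level $y_1$. So $B(0,y)$ is a probability, and $B(0,y)\leq1$. With $\theta=5d/(5d+1)$, it follows that $m_{q/\theta}\leq m_q^\theta$. By H\"older's inequality,
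\[
\sum_ym_{q/\theta}(y)^2\leq\Bigl(\sum_y(1+\|y\|)^{1/4}m_q(y)^2\Bigr)^{\theta}\Bigl(\sum_y(1+\|y\|)^{-5d/4}\Bigr)^{1-\theta}<\infty .
\]
Since $\theta<1$ does not depend on $q$, the result follows by iteration from Lemma~\ref{lem-two}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th-ballistic}]
By Lemma~\ref{lem-all} and Proposition~\ref{prop-criterion}, the Ney--Spitzer property holds near $u^0=\nabla F(0)/\|\nabla F(0)\|$, and $\alpha(u^0)=0$. By \eqref{eq-off} and the bound on $1/\varphi_{u^0}$, the function $G(0,\cdot)$ is summable outside any open cone containing $u^0$. So the walk tends to infinity in the direction $u^0$, and $u^0=\mathrm v/\|\mathrm v\|$.

Along almost every trajectory, the Martin kernel thus converges to $h_{u^0}/h_{u^0}(0)$. The law of the limit point of the walk represents the constant function $1$, and it is here a point mass. Hence $h_{u^0}=\varphi_{u^0}$ is constant in $x$. By ergodicity it equals $1$. Its minimality means that bounded harmonic functions are constant.
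\end{proof}

\section{Proof of Theorem~\ref{th-low}}

We use a direction of bounded curvature, as do Newman and Piza~\cite{NP}, and a small change of the law of the environment, as do Chatterjee~\cite{Ch} and Bates and Chatterjee~\cite{BC}.

Suppose that the family $X(y)$ is tight. We may assume that the cone over $U$ is convex, and we extend $a$ to it by $a(y)=\|y\|a(u_y)$. We have
\[
G(0,y+y')\geq G(0,y)\,G(y,y+y')/G(y,y),
\]
and $G(y,y)\leq1/(1-\inf P)$. Apply this to $ny$ and $ny'$ and let $n\to\infty$. Tightness gives $a(y+y')\leq a(y)+a(y')$ for lattice points of the cone. By homogeneity and continuity, $a$ is convex. By Alexandrov's theorem, it has a second order expansion at some $u\in U$. Let $z^\perp$ be the component of $z$ orthogonal to $u$. In a conical neighborhood of $u$ we then have
\begin{equation}\label{eq-curv}
0\leq a(z)-\nabla a(u)\cdot z\leq C\|z^\perp\|^2/(z\cdot u).
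\end{equation}

Let $y$ be a lattice point nearest to $nu$. For a large fixed $t_0$, put
\[
Q=\{z\in\Z^d:\ t_0\leq z\cdot u\leq n/2,\ \|z^\perp\|^2\leq z\cdot u\},\qquad V=\sum_{z\in Q}\|z\|^{-2\nu}.
\]
Then $V$ is of order $\sum_{k\leq n}k^{-\nu}$. It tends to infinity with $n$, because $d\leq3$. Choose a path from $0$ to $y$ with probability proportional to its weight, and let $\beta_z$ be its mean number of visits to $z$. For $z\in Q$, \eqref{eq-curv} gives $a(z)+a(y-z)-a(y)\leq C$, and therefore
\begin{equation}\label{eq-visits}
\beta_z=\frac{G(0,z)G(z,y)}{G(0,y)}\geq c\,\|z\|^{-\nu}\exp\bigl(X(z)+X^z(y-z)-X(y)\bigr).
\end{equation}
Here $X^z$ denotes $X$ in the environment shifted by $z$.

Let $\tilde\xi$ be an independent copy of $\xi$. Independently for each $z\in Q$, put $\xi'_z=\max(\xi_z,\tilde\xi_z)$ with probability $\theta_z=\|z\|^{-\nu}V^{-1/2}$. In all other cases put $\xi'_z=\xi_z$. The law of the maximum has a density in $[0,2]$ with respect to the law of $\xi_z$. So the density of $\xi'$ with respect to $\xi$ has second moment at most $\prod_z(1+\theta_z^2)\leq e$. By the Cauchy--Schwarz inequality, the variables $X'(y)$ computed in the environments $\xi'$ are also tight as $n\to\infty$. By Jensen's inequality,
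\begin{equation}\label{eq-gain}
X'(y)-X(y)\geq\sum_{z\in Q}\beta_z\log(\xi'_z/\xi_z).
\end{equation}

Choose $s<s'$ with $2\eta:=\bP(\xi_0\leq s)>0$ and $\bP(\xi_0\geq s')>0$. Call $z\in Q$ \emph{good} if $\xi_z\leq s$ and the three variables in the exponent of \eqref{eq-visits} are at most $K$ in absolute value. For large $K$, each $z$ is good with probability at least $\eta$. The sum $Y=\sum_{z\text{ good}}\|z\|^{-2\nu}$ is at most $V$ and has mean at least $\eta V$. So $\bP(Y\geq\eta V/2)\geq\eta/2$. Given $\xi$, the variable
\[
J=\sum_{z\text{ good}}\|z\|^{-\nu}\1_{\{\xi'_z\geq s'\}}
\]
is a sum of independent variables in $[0,1]$, with mean $\bP(\xi_0\geq s')\,Y/\sqrt V$. By Chebyshev's inequality, for large $n$, we have $J\geq c\sqrt V$ with probability at least $\eta/4$. By \eqref{eq-visits} and \eqref{eq-gain}, $X'(y)-X(y)\geq cJ$. Since $V\to\infty$, this contradicts the tightness of $X(y)$ and $X'(y)$.

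Finally, the Ney--Spitzer property on $U$ would make $X(y)$ tight on every relatively compact open subset of $U$, with $a(u)=\alpha(u)\cdot u$. This proves the last assertion. \qed

\end{document}
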